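\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fj}{\mathfrak j}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Closed Hamiltonian stationary Lagrangian surfaces]
{The topology of closed Hamiltonian stationary Lagrangian surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

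\begin{abstract}
We prove that every closed surface with a Lagrangian embedding in $\C^2$
has a Hamiltonian stationary one. The closed embedded Hamiltonian
stationary surfaces are therefore, topologically, the torus and the
nonorientable surfaces of Euler characteristic $-4,-8,-12,\dots$. In
particular, the Lagrangian analogue of Alexandrov's theorem fails. We
also construct immersed orientable examples of every positive genus, and
nonflat embedded examples in the unit ball with connected Legendrian
free boundary.
\end{abstract}

\maketitle

\section{Introduction}

The global theory of constant mean curvature surfaces in $\R^3$ asks
which topological types can occur. Spheres are round by Hopf's theorem,
and so are closed embedded surfaces by Alexandrov's theorem. Wente and
Kapouleas \cite{Wente,Kapouleas1,Kapouleas2} showed that immersed
examples exist in every positive genus. We study the same question for
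the critical points of area in Lagrangian geometry.

Let $u:M\to\C^2$ be a Lagrangian immersion of a surface. After a local
choice of orientation, its Lagrangian angle $\beta$ is defined by
$u^*(dz_1\wedge dz_2)=e^{i\beta}dA$. The Maslov form $d\beta$ does not
depend on this choice, and the mean curvature vector is $i\nabla\beta$.
Two conditions on the symmetric tensor $\nabla d\beta$ play the role of
constant mean curvature. The Maslov form is \emph{conformal} if the
trace-free part vanishes. The immersion is \emph{Hamiltonian stationary}
if the trace vanishes, that is,
\begin{equation}\label{eq:HS}
\Delta\beta=0.
\end{equation}
Oh \cite{Oh} showed that \eqref{eq:HS} is the Euler--Lagrange equation
of area under Hamiltonian deformations.

The first condition is rigid. Castro and Urbano \cite{CU93} classified
the closed orientable surfaces with conformal Maslov form, and Ros and
Urbano \cite{RU} characterized the Whitney sphere in all dimensions. For
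the Legendrian capillary boundary condition of Li, Wang and Weng
\cite{LWW}, Gao, Luo, Ma and Yin \cite{GLMY} proved that a ball with
conformal Maslov form is flat or lies in a Whitney sphere. Gao, Ma and
Yao \cite{GMY} proved, with no topological hypothesis, that a minimal
Lagrangian with connected Legendrian capillary boundary is an equatorial
disk. Gaia \cite{Gaia} obtained a rigidity theorem for free boundary
Hamiltonian stationary disks. In $\mathbb{CP}^2$, Luo, Ma and Yin
\cite{LMY} showed that the Clifford torus is the only embedded minimal
Lagrangian torus.

Much less is known about closed solutions of the variational equation
\eqref{eq:HS}. The basic examples are the product tori
$S^1(r_1)\times S^1(r_2)$. Castro and Urbano \cite{CU98} found further
immersed tori, and H\'elein and Romon \cite{HR1,HR2} described all tori
by a linear representation formula; see also Anciaux \cite{Anciaux}.
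Mironov \cite{Mironov} constructed Klein bottles, as well as embedded
examples in higher dimensions. Schoen and Wolfson \cite{SW} developed
the minimization theory, in which conical singularities appear. To our
knowledge, no smooth closed example in $\C^2$ with negative Euler
characteristic has been known, and no closed embedded example other than
the product tori.

Symplectic topology limits what is possible. A closed connected surface
has a Lagrangian embedding in $\C^2$ exactly when it is a torus, or is
nonorientable with negative Euler characteristic divisible by four. The
embeddings are due to Givental \cite{Givental}. For the divisibility
condition see Audin \cite{Audin}. The Klein bottle was excluded by
Shevchishin \cite{Shevchishin} and Nemirovski \cite{Nemirovski}. Our
main result is that \eqref{eq:HS} imposes no further restriction.

\begin{theorem}\label{thm:main}
A closed connected surface $M$ admits a smooth Hamiltonian stationary
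Lagrangian embedding in $\C^2$ if and only if $M$ is a torus, or $M$ is
nonorientable and $\chi(M)=-4n$ for some $n\geq1$.
\end{theorem}

We also settle the existence problem for orientable immersed surfaces.

\begin{theorem}\label{thm:genus}
A closed connected orientable surface of genus $g$ admits a smooth
Hamiltonian stationary Lagrangian immersion in $\C^2$ if and only if
$g\geq1$. The immersion can be chosen so that it does not factor through
a nontrivial covering.
\end{theorem}

The last theorem shows that the rigidity theorem of \cite{GMY} does not
extend from minimal to Hamiltonian stationary surfaces, even for
embeddings with contact angle $\pi/2$.

\begin{theorem}\label{thm:boundary}
For every $n\geq1$ there is a compact connected embedded Hamiltonian
stationary Lagrangian surface in the closed unit ball of $\C^2$ with
Euler characteristic $1-4n$ and the following properties. It is
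nonorientable, smooth in its interior, and of class $C^1$ up to the
boundary. Its interior lies in the open ball. Its boundary is a single
Legendrian curve in the unit sphere, along which it meets the sphere
orthogonally.
\end{theorem}

We do not decide whether an embedded Hamiltonian stationary torus must
be a product, nor whether immersed nonorientable examples exist with
$\chi\equiv2\pmod 4$.

The surfaces of Theorem \ref{thm:main} are obtained from a chain of
Clifford tori by replacing each intersection point with a small neck.
Topologically this is Lagrangian surgery \cite{Polterovich}. The necks
are modeled on those of Lawlor \cite{Lawlor}, which have been used to
desingularize special Lagrangians \cite{Butscher,Lee}. The difficulty is
that each neck exerts a force on the tori it joins, and in an open chain
these forces must be cancelled link by link. We cancel them with a small
flux of $d\beta$ through the necks. This needs a link for which symmetry
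leaves only one force. To reach every multiple of four, the link must
also have exactly two intersection points. We obtain such a link by
alternating two positions of the Clifford torus.

The analysis is carried out on the first-order system of H\'elein and
Romon, which is linear once $\beta$ is given. We use the splicing method
for pseudoholomorphic curves (see \cite{MS}), and we remove the
obstructions with a conservation law, following the balancing principle
of Kapouleas. Theorem \ref{thm:genus} is proved differently. It combines
a mixed eigenvalue problem on a rectangle with a reflection argument in
the manner of Lawson \cite{Lawson}.

Section~2 introduces the linear system and the chain of tori. Section~3
constructs the orientable surfaces. Section~4 contains the gluing
argument, and Section~5 adapts it to the ball. The three theorems are
deduced in Section~6.

\section{Preliminaries}

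We recall the first-order form of the equation and then describe the
configuration to be glued.

\subsection{The linear system}

Put
\[
j(z_1,z_2)=(-\bar z_2,\bar z_1),\qquad J_\beta=e^{i\beta}j .
\]
Since $j$ is antilinear, $J_\beta^2=-1$. For $v\neq0$, the vectors $v$
and $J_\beta v$ are Hermitian orthogonal and have equal length, and
$\det(v,J_\beta v)=e^{i\beta}|v|^2$. They therefore span an oriented
Lagrangian plane of angle $\beta$.

Let $(X,\fj)$ be a Riemann surface and $\beta:X\to\R/2\pi\mathbb Z$ a
function. For $u:X\to\C^2$ define
\begin{equation}\label{eq:A}
\cA u=du+J_\beta\circ du\circ\fj .
\end{equation}
This elliptic operator takes values in the bundle $E_{\fj,\beta}$ of
$\C^2$-valued one-forms $\varpi$ with $\varpi\circ\fj=-J_\beta\varpi$.
In a holomorphic coordinate $x+iy$, the equation $\cA u=0$ reads
\begin{equation}\label{eq:CR}
u_y=J_\beta u_x .
\end{equation}
The operator does not change if $(\fj,\beta)$ is replaced by
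$(-\fj,\beta+\pi)$, so it also makes sense on nonorientable surfaces. If
$Q$ is unitary and $\kappa(z)=\bar z$, then
\begin{equation}\label{eq:conj}
QJ_\beta Q^{-1}=(\det Q)J_\beta,\qquad \kappa J_\beta\kappa=J_{-\beta}.
\end{equation}

The following facts are standard; compare \cite{HR1,GOR}.

\begin{lemma}\label{lem:basic}
Let $\beta$ be smooth, and let $u$ be a $C^1$ solution of $\cA u=0$.
Then $u$ is smooth. Where $du\neq0$, it is a conformal Lagrangian
immersion with angle $\beta$, and it is Hamiltonian stationary if
$\beta$ is harmonic. If $\xi+if$ is the first component of $u$, then
\begin{equation}\label{eq:conservation}
\diver(\nabla\xi+f\nabla\beta)=f\,\Delta\beta .
\end{equation}
\end{lemma}

\begin{proof}
Smoothness follows from ellipticity. The second assertion follows from
\eqref{eq:CR} and the conformal invariance of harmonicity. Since
$u_x=-J_\beta u_y$, we have
\[
\Delta u=-\partial_x(e^{i\beta}ju_y)+\partial_y(e^{i\beta}ju_x)
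=i(\beta_xu_x+\beta_yu_y).
\]
Thus $\Delta\xi=-\langle\nabla\beta,\nabla f\rangle$, which is
\eqref{eq:conservation}.
\end{proof}

\subsection{A chain of Clifford tori}

Let $X_k$, $k\geq0$, be copies of the flat torus
$\R^2/\langle(\pi,\pi),(\pi,-\pi)\rangle$, with coordinates
$(\phi,\psi)$. Put $d=2\cos(\pi/8)$ and
\begin{equation}\label{eq:U}
U_k(\phi,\psi)=\bigl(kd+e^{i\phi}\cos\psi,\ i^ke^{i\phi}\sin\psi\bigr),
\qquad
\beta^0_k=2\phi+(k+1)\frac\pi2 .
\end{equation}
The map $U_k$ embeds $X_k$ as a Clifford torus $T_k$ in the unit sphere
about $(kd,0)$. It satisfies
$\partial_\psi U_k=J_{\beta_k^0}\partial_\phi U_k$.

Let $\Gamma$ be the group of order four generated by
$\rho(z)=(z_1,-z_2)$ and $\kappa$. Each $U_k$ is equivariant for the
action
\[
\rho(\phi,\psi)=(\phi,-\psi),\qquad
\kappa(\phi,\psi)=(-\phi,(-1)^k\psi).
\]
Note that $\kappa$ preserves the orientation of $X_k$ exactly when $k$
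is odd. We call a real function $b$ \emph{odd} if $b\circ\rho=b$ and
$b\circ\kappa=-b$. Suppose that the conformal structure is
$\Gamma$-invariant and that $\beta-\beta_k^0$ is odd. Then
\eqref{eq:conj} shows that $\cA$ commutes with $\Gamma$.

For $k\geq1$ define the \emph{nodes}
\[
p_k=(\pi/8,0)\in X_{k-1},\qquad q_k=(7\pi/8,0)\in X_k .
\]

\begin{lemma}\label{lem:chain}
The tori $T_k$ and $T_l$ are disjoint if $|k-l|\geq2$. The tori
$T_{k-1}$ and $T_k$ meet transversally, and only at the two points
$O_k=U_{k-1}(p_k)=U_k(q_k)$ and $\kappa O_k$. Moreover,
\begin{equation}\label{eq:angles}
\beta^0_k(q_k)=\beta^0_{k-1}(p_k)+2\pi .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion holds because $d>1$. Let $z\in T_{k-1}\cap T_k$, and
put $w=z_1-(k-1)d$ and $w'=z_1-kd$. Then $|w|^2=|w'|^2=1-|z_2|^2$. If
$z_2\neq0$, then $w\in i^{1-k}z_2\R$ and $w'\in i^{-k}z_2\R$ are
perpendicular. This gives $d^2=|w|^2+|w'|^2<2$, whereas
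$d^2=2+\sqrt2$. Hence $z_2=0$ and $w=e^{\pm i\pi/8}$.

The tangent plane of $T_k$ at $U_k(\phi,0)$ is
$ie^{i\phi}\R\oplus i^ke^{i\phi}\R$. At $O_k$, the lines of the two tori
differ by the angle $3\pi/4$ in the first factor and by $5\pi/4$ in the
second. This proves transversality. Equation \eqref{eq:angles} follows
from \eqref{eq:U}.
\end{proof}

\subsection{The linearized system on a torus}

A section of $E_{\fj,\beta}$ on $X_k$ is determined by its value on
$\partial_\psi$. Vary the metric to $d\phi^2+e^{2\tau}d\psi^2$, the
angle to $\beta_k^0+b$, and the map to $U_k+v$. The linearization of
$\cA u(\partial_\psi)$ is then
\begin{equation}\label{eq:L}
\mathcal L(v,b,\tau)
=v_\psi-J_{\beta_k^0}v_\phi-(\tau+ib)\,\partial_\psi U_k .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $b_*$ be a smooth odd function on $X_k$ with
$\int b_*\sin\phi\cos\psi\neq0$. Let $v$ range over the equivariant maps
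of class $C^{1,1/4}$, and let $s,\tau\in\R$. Then
$(v,s,\tau)\mapsto\mathcal L(v,sb_*,\tau)$ has a bounded right inverse
on the equivariant sections of class $C^{0,1/4}$.
\end{lemma}

\begin{proof}
The unitary map $\operatorname{diag}(1,i^k)$ normalizes $\Gamma$ and
takes $T_0$ to a translate of $T_k$. We may thus assume $k=0$.
Equivariant maps and sections have Fourier expansions
\begin{align*}
v&=e^{i\phi}\sum\bigl(a_{ml}e^{im\phi}\cos l\psi,\
        c_{ml}e^{-im\phi}\sin l\psi\bigr),\\
F&=e^{i\phi}\sum\bigl(A_{ml}e^{im\phi}\sin l\psi,\
        B_{ml}e^{-im\phi}\cos l\psi\bigr),
\end{align*}
with real coefficients, where $l\geq0$ and $m+l$ is odd. Since
$e^{i\beta^0_0}=ie^{2i\phi}$, the equation $\mathcal L(v,0,0)=F$ becomes
\[
A_{ml}=-l\,a_{ml}+(1-m)c_{ml},\qquad
B_{ml}=-(1+m)a_{ml}+l\,c_{ml}\qquad(l\geq1),
\]
together with $B_{m0}=-(1+m)a_{m0}$. The determinant of the first system
is $1-m^2-l^2$. The equation is therefore solvable exactly when
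\begin{equation}\label{eq:obstructions}
A_{01}-B_{01}=0,\qquad B_{-1,0}=0 .
\end{equation}
In that case the Fourier series gives a $W^{1,2}$ solution depending
linearly on $F$. Schauder estimates bound it in $C^{1,1/4}$.

It remains to adjust the two numbers in \eqref{eq:obstructions}. We have
\[
\mathcal L(0,b,\tau)=e^{i\phi}(\tau+ib)(\sin\psi,-\cos\psi).
\]
The parameter $\tau$ contributes $2\tau$ to the first number and nothing
to the second. The function $b_*$ contributes the mean value of
$-b_*\sin\phi\cos\psi$ to the second, and this is not zero.
\end{proof}

\section{Orientable surfaces of higher genus}

Fix $g\geq2$, and put
\[
N=2g-2,\qquad \ell=2\pi\,\frac{N+1}{N}\in(2\pi,3\pi].
\]
We construct one piece of the surface with $\beta=x$ and then reflect
it. Let $a$ be a real solution of
\begin{equation}\label{eq:helmholtz}
\Delta a+\tfrac14a=0 .
\end{equation}
Define $u=(z_1,z_2)$ by
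\begin{equation}\label{eq:ansatz}
z_1=e^{ix/2}a,\qquad
dz_2=e^{ix}*d\bar z_1
=e^{ix/2}\bigl(-a_y\,dx+(a_x-\tfrac i2a)\,dy\bigr).
\end{equation}
The last form is closed by \eqref{eq:helmholtz}, and $u$ satisfies
\eqref{eq:CR} with $\beta=x$.

\subsection{The period problem}

For $h>0$ and $\pi\leq s\leq\ell$, consider the rectangle
$R=[0,\ell]\times[0,h]$. Impose the Dirichlet condition on the bottom
side and on $[0,s]\times\{h\}$. Impose the Neumann condition on the rest
of the boundary. Let $\lambda(s,h)$ be the first eigenvalue. It is
simple and has a positive eigenfunction.

Rescale $y$ so that the rectangle is fixed. The Rayleigh quotient shows
that $\lambda$ is strictly decreasing in $h$ and that
\[
(\pi/2h)^2\leq\lambda(s,h)\leq(\pi/h)^2 .
\]
The eigenvalue is continuous in $(s,h)$, and the normalized
eigenfunction is continuous in $W^{1,2}$. Indeed, the Dirichlet
conditions pass to weak limits as $s$ varies. Conversely, a point has
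zero capacity, so an admissible function can be approximated by
admissible functions vanishing near $(s,h)$. There is consequently a
unique $h(s)\in[\pi,2\pi]$ with $\lambda(s,h(s))=1/4$, and it is
continuous in $s$. Let $a$ be the corresponding positive eigenfunction,
and define $u$ by \eqref{eq:ansatz}.

For $s<\ell$ we regard $R$ as a pentagon with fifth vertex $(s,h)$.

\begin{lemma}\label{lem:immersion}
Let $s<\ell$. Extend $a$ oddly across the Dirichlet sides and evenly
across the Neumann sides. Near $(s,h)$, do this in the coordinate
$\omega$ given by $\omega^2=(x-s)+i(y-h)$. Then \eqref{eq:ansatz}
defines a smooth immersion near every point of $R$.
\end{lemma}

\begin{proof}
Away from $(s,h)$, the extension is a weak solution of
\eqref{eq:helmholtz} and hence is smooth. Near $(s,h)$, the rectangle
corresponds to the quadrant $-\pi/2\leq\arg\omega\leq0$. The extension
is even under $\omega\mapsto\bar\omega$ and odd under
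$\omega\mapsto-\bar\omega$. It solves $\Delta_\omega a+|\omega|^2a=0$ in
a full disk, so it is smooth. The function $x=s+\re\omega^2$ is smooth
and harmonic there. Thus $u$ is smooth and satisfies $\cA u=0$.

Off the closed Dirichlet sides we have $a>0$ by the strong maximum
principle. Hence $\partial_xz_1=e^{ix/2}(a_x+\frac i2a)\neq0$. At a
point of a closed Dirichlet side, the even reflections make $a$ positive
on a half-disk and zero on its diameter. This includes the point
$\omega=0$. The Hopf lemma gives $dz_1=e^{ix/2}da\neq0$ there.
\end{proof}

By \eqref{eq:ansatz}, the function $z_2$ is constant on the Neumann part
of the top side. We normalize this constant to be zero. Then
$\re(e^{-i\ell/2}z_2)=0$ on the right side. On the left side, $\re z_2$
is a constant, which we denote by $-\cP(s)$.

\begin{lemma}\label{lem:period}
There is an $s\in(\pi,\ell)$ with $\cP(s)=0$.
\end{lemma}

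\begin{proof}
Integrate $dz_2$ from $(0,h)$ to $(\ell,h)$, first along the top side
and then along the other three sides. This gives
\begin{align*}
\cP(s)&=-\int_0^s\cos\frac x2\,a_y(x,h)\,dx\\
&=-\int_0^\ell\cos\frac x2\,a_y(x,0)\,dx
+\frac12\sin\frac\ell2\int_0^ha(\ell,y)\,dy .
\end{align*}
The second expression is continuous for $s\in[\pi,\ell]$, by interior
estimates for the reflected function and continuity of the trace. Since
$a_y<0$ on the Dirichlet part of the top side, the first expression
gives $\cP(\pi)>0$. For $s=\ell$ we have $h=2\pi$, and $a$ is a positive
multiple of $\sin(y/2)$. Hence $\cP(\ell)$ is a positive multiple of
$\sin(\ell/2)$, which is negative.
\end{proof}

\subsection{The reflected surface}

\begin{proposition}\label{prop:genus}
For every $g\geq2$ there is a Hamiltonian stationary Lagrangian
immersion of the closed orientable surface of genus $g$ which does not
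factor through a nontrivial covering.
\end{proposition}

\begin{proof}
Take $s$ as in Lemma \ref{lem:period}, and put
$\sigma(z)=(\bar z_1,-\bar z_2)$. By \eqref{eq:ansatz} and the boundary
values of $z_2$, the extension of $u$ across each side of the pentagon
is given by a linear isometry. These isometries are
\[
\sigma\ \ \text{(left)},\qquad e^{i\ell}\sigma\ \ \text{(right)},\qquad
-\rho\ \ \text{(both Dirichlet sides)},\qquad
\rho\ \ \text{(Neumann top side)}.
\]
Here $e^{i\ell}=e^{2\pi i/N}$ and $N$ is even. They therefore generate
the group
\[
G=\{e^{2\pi im/N}\rho^\mu\sigma^\nu\}
\]
of order $4N$, which is the product of a dihedral group and
$\langle\rho\rangle$. The isometries of two adjacent sides are distinct
commuting involutions.

Form $M$ from $G\times R$ by gluing $\{\gamma\}\times R$ to
$\{\gamma\gamma'\}\times R$ along each side, where $\gamma'$ is the
isometry of that side. Four pentagons meet at each vertex. Thus $M$ is a
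closed connected surface, with charts given by Lemma
\ref{lem:immersion}. By Lemma \ref{lem:basic}, the map
$(\gamma,p)\mapsto\gamma u(p)$ is a Hamiltonian stationary Lagrangian
immersion. The character $(-1)^{\mu+\nu}$ of $G$ takes the value $-1$ on
the isometry of every side, so $M$ is orientable. Finally,
\[
\chi(M)=4N\Bigl(1-\frac52+\frac54\Bigr)=2-2g .
\]

Let $o\in M$ be the vertex $(s,h)$, and let $L$ be the germ of the
immersed surface at $o$. The zeros of $d\beta$ are exactly the points
$\gamma o$. If the immersion factored through a nontrivial covering,
some point $\gamma o\neq o$ would have the same germ. Thus
$\gamma L=L$. The curve $L\cap\{z_1=0\}$ is preserved by $\gamma$, and
along it $\beta=s-|\omega|^2$ has a strict maximum at $o$. Antiunitary
elements reverse $d\beta$, so $\gamma=e^{2\pi im/N}\rho^\mu$. The
tangent plane of $L$ projects onto the line $e^{is/2}\R$ in the first
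factor, so $e^{2\pi im/N}=\pm1$. Then $\gamma$ fixes $o$, which is a
contradiction.
\end{proof}

\section{Gluing the chain}

In this section we prove the following result.

\begin{proposition}\label{prop:gluing}
For every $n\geq1$ there is a closed connected nonorientable embedded
Hamiltonian stationary Lagrangian surface in $\C^2$ with Euler
characteristic $-4n$.
\end{proposition}

We use the tori $X_0,\dots,X_n$. The construction depends on a small
neck parameter $t>0$ and on fluxes $\eps=(\eps_1,\dots,\eps_n)$ with
\begin{equation}\label{eq:cube}
|\eps_k|\leq t^{1/4}.
\end{equation}

\subsection{The spliced equations}

At a node $(\phi_0,0)$ equal to $p_k$ or $q_k$, use the coordinate
$\zeta=(\phi-\phi_0)+i\psi$. Primed quantities refer to the other node
of the pair $\{p_k,q_k\}$. Choose $r_0>0$ so small that the disks
$|\zeta|\leq2r_0$ and their $\kappa$-images are disjoint. By Lemma
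\ref{lem:chain}, we may also assume that
\begin{equation}\label{eq:bidisk}
(\zeta,\zeta')\longmapsto U(\zeta)+U'(\zeta')-O_k
\end{equation}
embeds the closed bidisk of radius $r_0$. We identify coordinates by
\[
\zeta\zeta'=t .
\]
This is compatible with $\rho$, which conjugates both coordinates. Every
construction below is transported to $\kappa p_k$ and $\kappa q_k$ by
$\kappa$.

We first introduce the unknowns. For small $\tau_k$ and $\theta_k$, with
$\theta_0=0$, choose equivariant diffeomorphisms $\Phi_k$ of $X_k$ which
depend smoothly on these parameters and equal the identity when they
vanish. On the disks $|\zeta|\leq r_0$ we require
\[
\Phi_k=(\phi,e^{-\tau_k}\psi)\ \text{ at }p_{k+1},\qquad
\Phi_k=(\phi+\theta_k,e^{-\tau_k}\psi)\ \text{ at }q_k .
\]
Give $X_k$ the metric $\Phi_k^*(d\phi^2+e^{2\tau_k}d\psi^2)$, with
Laplacian $\Delta_k$. On these disks the metric is $|d\zeta|^2$. The
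function $\beta_k^0\circ\Phi_k$ is harmonic. Put
\[
\beta_k=\beta_k^0\circ\Phi_k+b_k,
\]
where $b_k\in W^{2,4}(X_k)\subset C^1(X_k)$ is odd. Let
$u_k\in C^{1,1/4}(X_k,\C^2)$ be equivariant. Finally, fix a function
$w_k$ which is the product of $\sin\phi\cos\psi$ with a nonzero,
nonnegative, smooth invariant function vanishing on the disks. Then
$w_k$ is odd and
\begin{equation}\label{eq:w}
\int_{X_k}w_k\sin\phi\cos\psi>0 .
\end{equation}
Its coefficient $s_k\in\R$ is the last unknown.

Choose a smooth function $\alpha_0$ equal to $0$ on $[0,1]$ and to $1$
on $[2,\infty)$. At each node put
\begin{gather*}
\alpha=\alpha_0(t^{-2/3}|\zeta|),\qquad
\alpha'=\alpha_0(t^{-2/3}|\zeta'|),\qquad
\tilde\alpha=\alpha_0(2t^{-2/3}|\zeta|),\\
\Lambda=\bigl(1-\alpha_0(2|\zeta|/r_0)\bigr)\log|\zeta| .
\end{gather*}
The form $d\alpha'$ is supported in
$\frac12t^{1/3}\leq|\zeta|\leq t^{1/3}$, where $\alpha=1$. For a
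function $v$ near a node, write $v^\flat=v-v(0)$. The \emph{splice} of
$v$ with its partner $v'$ is
\begin{equation}\label{eq:splice}
Sv=v(0)+\alpha v^\flat+\alpha'v'^\flat .
\end{equation}
It equals $v$ for $|\zeta|\geq t^{1/3}$. If $D$ is a linear differential
operator that annihilates constants, then
\begin{equation}\label{eq:splice-identity}
D(Sv)=\alpha\bigl(Dv+[D,\alpha']v'^\flat\bigr)
+\alpha'\bigl(Dv'+[D,\alpha]v^\flat\bigr).
\end{equation}

Let $\mu=\eps_k$ at $p_k$ and $\mu=-\eps_k$ at $q_k$. Modify $\beta_k$
on each disk by setting
\begin{equation}\label{eq:betahat}
\hat\beta_k=\beta_k+\tilde\alpha\,(S\beta_k-\beta_k+\mu\Lambda).
\end{equation}
Thus $\hat\beta_k=S\beta_k+\mu\Lambda$ for $|\zeta|\geq t^{2/3}$. Let
$\cA_k$ be the operator \eqref{eq:A} for the chosen metric and the angle
$\hat\beta_k$. Let $\Pi$ be the orthogonal projection onto the bundle
$E_{\fj,\beta_k^0}$ of the unperturbed torus. We consider the system
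\begin{align}
\Delta_kb_k+\sum\bigl([\Delta,\alpha']\beta'^\flat+\mu\Delta\Lambda\bigr)
-s_kw_k&=0,\label{eq:E1}\\
\Pi\Bigl(\cA_ku_k+\sum[\cA_k,\alpha']u'^\flat\Bigr)&=0,\label{eq:E2}\\
u_k(q_k)-u_{k-1}(p_k)&=0,\label{eq:E3}\\
2\theta_k+b_k(q_k)-b_{k-1}(p_k)-\eps_k\log t&=0.\label{eq:E4}
\end{align}
The sums run over the nodes of $X_k$ and their $\kappa$-images, and
$\Delta\Lambda$ is computed on $\zeta\neq0$. The first two equations are
imposed for $0\leq k\leq n$, and the last two for $1\leq k\leq n$.

The left-hand sides define a map $\cF_{t,\eps}$ between Banach spaces
that do not depend on $t$. Its four components are an odd $L^4$
function, an equivariant $C^{0,1/4}$ section, a point of
$\C\times\{0\}$, and a real number. Let $\cF_0$ be the map obtained by
deleting both sums and the term $\eps_k\log t$, and replacing
$\hat\beta_k$ by $\beta_k$. It vanishes at the base point, where
$u_k=U_k$ and all other unknowns are zero.

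\subsection{Solving the spliced equations}

\begin{lemma}\label{lem:estimate}
On a fixed ball about the base point, $\cF_{t,\eps}$ converges to
$\cF_0$ in $C^1$ as $t\to0$, uniformly for $\eps$ in \eqref{eq:cube}.
\end{lemma}

\begin{proof}
A function bounded by $A$, with gradient bounded by $B$, has $C^{0,1/4}$
norm at most $C(A+A^{3/4}B^{1/4})$. We have $|v^\flat|\leq C|\zeta|$,
$|v'^\flat|\leq Ct/|\zeta|$ and $|d\zeta'/d\zeta|=t/|\zeta|^2$, with
constants controlled by the $C^1$ norms near the nodes. Up to such
constants we obtain the following bounds:
\[
\begin{array}{l|c|c|c}
&A&B&C^{0,1/4}\text{ norm}\\ \hline
\tilde\alpha(\alpha-1)\beta^\flat&t^{2/3}&1&t^{1/2}\\
\tilde\alpha\alpha'\beta'^\flat&t^{1/3}&t^{-1/3}&t^{1/6}\\
\mu\tilde\alpha\Lambda&t^{1/4}|\log t|&t^{-5/12}|\log t|&t^{1/12}|\log t|\\
u'^\flat d\alpha'&t^{1/3}&1&t^{1/4}
\end{array}
\]
The function $[\Delta,\alpha']\beta'^\flat$ is bounded and is supported
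on a set of area $O(t^{2/3})$. Its $L^4$ norm is therefore
$O(t^{1/6})$. The terms $\mu\Delta\Lambda$ and $\eps_k\log t$ also tend
to zero.

All these expressions are affine in the unknowns, and the same bounds
hold for their linear parts. They enter \eqref{eq:E1}--\eqref{eq:E4}
through sums, products, and the smooth map $b\mapsto e^{ib}$ of the
Banach algebra $C^{0,1/4}$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:right-inverse}
The derivative of $\cF_0$ at the base point has a bounded right inverse.
\end{lemma}

\begin{proof}
Write the variation of $u_k$ as $v_k+dU_k(\dot\Phi_k)$, where
$\dot\Phi_k$ is the variation of $\Phi_k$. Since $\cA$ is natural under
diffeomorphisms, the first two linearized expressions are
\[
\Delta b_k-s_kw_k,\qquad \mathcal L(v_k,b_k,\tau_k).
\]
The Laplacian is an isomorphism from odd $W^{2,4}$ functions to odd
$L^4$ functions. The first equation therefore determines $b_k$ in the
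form $b_k^1+s_kb_*$, with $b_*=\Delta^{-1}w_k$. The function
$\sin\phi\cos\psi$ has eigenvalue $-2$, so \eqref{eq:w} shows that $b_*$
satisfies the hypothesis of Lemma \ref{lem:linear}. That lemma solves
the second equation for $(v_k,s_k,\tau_k)$.

Without changing these two equations, we may still choose $\theta_k$ and
add
\[
c\,(1,0)+r\bigl(U_k-(kd,0)\bigr),\qquad c,r\in\R,
\]
to $v_k$. If $q_k=(\phi_0,0)$, the effect on the $k$th pair of equations
\eqref{eq:E3}, \eqref{eq:E4} is
\[
(\theta_k,c,r)\longmapsto
\bigl(ie^{i\phi_0}\theta_k+c+re^{i\phi_0},\ 2\theta_k\bigr)\in\C\times\R .
\]
This map is invertible because $e^{i\phi_0}$ is not real. Pairs with
smaller index are not affected. We can thus solve them successively for
$k=1,\dots,n$.
\end{proof}

The contraction principle now gives a solution of
\eqref{eq:E1}--\eqref{eq:E4} for all small $t$ and all $\eps$ in
\eqref{eq:cube}. The solution is continuous in $\eps$, and it tends to
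the base point as $t\to0$, uniformly in $\eps$. For small $t$, the
projection $\Pi$ is injective on the bundle in which $\cA_k$ takes its
values. We may therefore omit $\Pi$ from \eqref{eq:E2}.

Remove the disks $|\zeta|\leq t^{2/3}$ from the tori, and glue the
annuli $t^{2/3}<|\zeta|<t^{1/3}$ by $\zeta\zeta'=t$. This gives a closed
connected conformal surface $M$ with $2n$ necks, so $\chi(M)=-4n$. The
gluing at $(p_k,q_k)$ respects the orientations. The gluing at
$(\kappa p_k,\kappa q_k)$ does not, because $\kappa$ reverses the
orientation of exactly one of $X_{k-1}$ and $X_k$. Hence $M$ is
nonorientable.

By \eqref{eq:E3}, the splices $Su_k$ agree on the annuli and define a
map $u:M\to\C^2$. On the annulus joining $p_k$ to $q_k$, we have
\[
\hat\beta_k-\hat\beta_{k-1}
=\beta_k(q_k)-\beta_{k-1}(p_k)-\eps_k\log t=2\pi,
\]
by \eqref{eq:angles} and \eqref{eq:E4}. The $\hat\beta_k$ therefore
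define an angle $\beta$, and hence an operator $\cA$, on $M$. Apply
\eqref{eq:splice-identity} to $\cA$ and to the conformally invariant
operator $d*d$. Equations \eqref{eq:E1} and \eqref{eq:E2} give
\begin{equation}\label{eq:almost}
\cA u=0\quad\text{on }M,\qquad
\Delta\beta=s_kw_k\quad\text{on the part of $M$ in }X_k .
\end{equation}
In particular, $\beta$ and $u$ are smooth.

\subsection{Balancing and embeddedness}

\begin{lemma}\label{lem:balance}
For every small $t$ there is an $\eps$ in \eqref{eq:cube} such that
$s_0=\dots=s_n=0$.
\end{lemma}

\begin{proof}
Let $\xi+if$ be the first component of $u$. The vector field
$Y=\nabla\xi+f\nabla\beta$ is $\Gamma$-invariant. Let $\Theta_k(\eps)$
be its flux through the circle $|\zeta|=\sqrt t$ at $p_k$, in the
direction of increasing $|\zeta|$. The flux through the $\kappa$-image
of this circle is the same.

Near the circle we have $\alpha=\alpha'=1$, and on it
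$|d\zeta'/d\zeta|=1$. Hence, in the coordinate $\zeta$,
\[
|du|\leq C,\qquad
\frac{\partial\beta}{\partial|\zeta|}=\frac{\eps_k}{\sqrt t}+O(1),\qquad
f=f_k+o(1),
\]
where $f_k=\im z_1(O_k)>0$. It follows that
\[
\Theta_k(\eps)=2\pi\eps_k\bigl(f_k+o(1)\bigr)+O(t^{1/2}),
\]
uniformly in $\eps$. Thus $\Theta_k$ is positive on the face
$\eps_k=t^{1/4}$ of the cube \eqref{eq:cube} and negative on the
opposite face. The Poincar\'e--Miranda theorem gives an $\eps$ for which
every $\Theta_k$ vanishes.

Integrate \eqref{eq:conservation} over the part of $X_k$ bounded by
these circles. By \eqref{eq:almost},
\[
s_k\int_{X_k}f\,w_k\,dA=0 .
\]
On the support of $w_k$, the function $f$ converges to
$\sin\phi\cos\psi$ as $t\to0$. The integral is therefore positive by
\eqref{eq:w}, and $s_k=0$.
\end{proof}

\begin{lemma}\label{lem:embedded}
For small $t$, the map $u$ is an embedding.
\end{lemma}

\begin{proof}
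Consider a neck $\{\zeta\zeta'=t:|\zeta|,|\zeta'|\leq r_0\}$, and put
\[
e(\zeta)=\bigl((\alpha'-1)u'^\flat\bigr)(t/\zeta).
\]
This function vanishes for $|\zeta|\leq\frac12t^{1/3}$. The function
$(\alpha'-1)u'^\flat$ is uniformly Lipschitz in $\zeta'$, so
$|de|\leq Ct^{1/3}$. Define $e'(\zeta')$ in the same way with the two
nodes exchanged. By \eqref{eq:splice}, on the neck $u$ is the
restriction of
\[
(\zeta,\zeta')\longmapsto
u_{k-1}(p_k)+u_{k-1}^\flat(\zeta)+u_k^\flat(\zeta')+e(\zeta)+e'(\zeta').
\]
As $t\to0$, this map converges in $C^1$ on the closed bidisk to the
embedding \eqref{eq:bidisk}. It is thus an embedding for small $t$.
Since $\zeta\zeta'=t$ is a smooth curve, $u$ embeds the neck.

On compact sets that avoid the nodes, $u$ converges to $U_k$ in $C^1$.
Hence $u$ is an immersion. Suppose that $u(x_t)=u(y_t)$ with
$x_t\neq y_t$ along a sequence $t\to0$. Pass to a subsequence so that
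the common image converges to a point of $T_0\cup\dots\cup T_n$. If this
point is a double point, then $x_t$ and $y_t$ eventually lie in one
neck. Otherwise, by Lemma \ref{lem:chain}, they converge to the same
point of one torus, and this point is not a node. Both cases contradict
what we have just proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gluing}]
Choose $t$ small and $\eps$ as in Lemma \ref{lem:balance}. Then $\beta$
is harmonic by \eqref{eq:almost}. Lemmas \ref{lem:basic} and
\ref{lem:embedded} show that $u$ is a Hamiltonian stationary Lagrangian
embedding of $M$.
\end{proof}

\section{Legendrian free boundary}

We replace the first torus of the chain by a flat disk. Put
$c=d-1/\sqrt2$. Let $X_0$ be the closed disk of radius $r_1$ in the
$(x_1,x_2)$-plane, and set
\[
U_0=(c+ix_1,\,x_2),\qquad \beta_0^0=\frac\pi2 .
\]
Here $r_1$ is so large that $T_1,\dots,T_n$ lie in the open ball $B$ of
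radius $r_1$ about $O=(c,0)$. The group $\Gamma$ acts on $X_0$ by
$\rho(x)=(x_1,-x_2)$ and $\kappa(x)=(-x_1,x_2)$. Redefine the first two
nodes as
\[
p_1=(1/\sqrt2,0)\in X_0,\qquad q_1=(3\pi/4,0)\in X_1 .
\]

The conclusions of Lemma \ref{lem:chain} still hold. Indeed,
$\re z_1\geq2d-1>c$ on $T_k$ for $k\geq2$. A point of $T_1$ in the plane
of the disk satisfies $\cos\phi\sin\psi=0$. If $\cos\phi=0$, then
$\re z_1=d\neq c$. Hence $\sin\psi=0$, and the only intersection points
are $O_1=(c+i/\sqrt2,0)$ and $\kappa O_1$. At $O_1$ the tangent planes
$i\R\oplus\R$ and $e^{i\pi/4}\R^2$ are transverse. Also
$\beta_1^0(q_1)=5\pi/2$, which is \eqref{eq:angles}.

On $X_0$ we keep the flat metric and omit $\tau_0$ and $s_0$. We take
\[
b_0=b+\mathcal H\eta .
\]
Here $b\in W^{2,4}$ is odd and vanishes on the boundary,
$\eta\in C^{0,1/4}(\partial X_0)$ is odd, and $\mathcal H$ denotes
harmonic extension. Thus $b_0\in C^{0,1/4}(X_0)$, its $C^1$ norm near
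the nodes is controlled, and $\Delta b_0=\Delta b$. We add to
\eqref{eq:E1}--\eqref{eq:E4} the boundary conditions
\begin{equation}\label{eq:BC}
|u_0-O|^2=r_1^2,\qquad \langle i(u_0-O),du_0\rangle=0
\qquad\text{on }\partial X_0 .
\end{equation}
The second equation concerns both the tangential and the normal
derivative. The left-hand sides are an invariant $C^{1,1/4}$ function
and an odd $C^{0,1/4}$ covector field along $\partial X_0$.

\begin{lemma}\label{lem:disk}
The linearization on $X_0$ of the first two components of $\cF_0$,
together with \eqref{eq:BC}, has a bounded right inverse.
\end{lemma}

\begin{proof}
After a similarity, $U_0$ is the inclusion of the unit disk of
$\R^2\subset\C^2$, with angle zero. Write the variation of $u_0$ as
$V+iZ$, with $V$ and $Z$ real. Up to constant factors, the linearized
expressions are
\[
\Delta b,\qquad \bar\partial V,\qquad \operatorname{curl}Z,\qquad
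\diver Z-b-\mathcal H\eta
\]
in the disk, and
\[
x\cdot V,\qquad x\cdot dZ-Z\cdot dx
\]
on the boundary. The Dirichlet problem determines $b$. The
Riemann--Hilbert problem for $(\bar\partial V,\,x\cdot V)$ is solvable
for all data. With $\eta=0$, the equations for $\operatorname{curl}Z$
and $\diver Z$ are solved by the Cauchy transform. These solution
operators are bounded in the stated spaces, and averaging over $\Gamma$
makes them equivariant.

It remains to correct the last boundary expression. We add $\nabla F$ to
$Z$, where $F$ is odd and $\Delta F=\mathcal H\eta$. This preserves the
interior equations. In polar coordinates $(r,\vartheta)$, it changes the
last expression by $dv$, where $v=rF_r-2F$. We must therefore prescribe
odd boundary values $v\in C^{1,1/4}$ and $v_r\in C^{0,1/4}$.

Odd functions on the circle are series in $\cos m\vartheta$ with $m$
odd. Let $F_m,\eta_m,v_m,v'_m$ be the coefficients of $F,\eta,v,v_r$ on
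the circle. The $m$th mode of $F$ is
\[
\Bigl(F_mr^m+\eta_m\frac{r^{m+2}-r^m}{4(m+1)}\Bigr)\cos m\vartheta .
\]
A direct computation gives
\[
\eta_m=\frac{2(m+1)}{m}\,(v_m'-mv_m),\qquad
F_m=\frac1{m-2}\Bigl(v_m-\frac{\eta_m}{2(m+1)}\Bigr).
\]
No denominator vanishes, because $m$ is odd. These Fourier multipliers
are classical pseudodifferential operators on the circle. They give
$\eta\in C^{0,1/4}$ and $F|_{r=1}\in C^{2,1/4}$, with bounds. Schauder
estimates then give $F\in C^{2,1/4}$ on the closed disk.
\end{proof}

\begin{proposition}\label{prop:boundary}
For every $n\geq1$, the ball $\overline B$ contains a surface with the
properties stated in Theorem \ref{thm:boundary}, relative to the sphere
$\partial B$.
\end{proposition}

\begin{proof}
The splicing terms are supported near the nodes, so Lemma
\ref{lem:estimate} is unchanged. In the proof of Lemma
\ref{lem:right-inverse}, use Lemma \ref{lem:disk} on $X_0$. The matching
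equations are solved as before, since that step uses parameters only on
$X_1,\dots,X_n$. We have $f_1=1/\sqrt2>0$, so the proof of Lemma
\ref{lem:balance} gives $s_1=\dots=s_n=0$. There is no source term on
the disk. Lemma \ref{lem:embedded} also applies.

We obtain a Hamiltonian stationary Lagrangian embedding $u$ of a
nonorientable surface with one boundary component and Euler
characteristic $1-4n$. It is of class $C^1$ up to the boundary. Since
$u_0\to U_0$ in $C^1$, the function $|u-O|$ increases radially near
$\partial X_0$. It equals $r_1$ on $\partial X_0$, and it is less than
$r_1$ elsewhere by uniform convergence.

By \eqref{eq:BC}, the vector $i(u-O)$ is normal to the surface along the
boundary. In particular, the boundary is Legendrian. Since the surface
is Lagrangian, $u-O$ is tangent to it, so it meets the sphere
orthogonally.
\end{proof}

\section{Proof of the main theorems}

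\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $M$ has a Lagrangian embedding in $\C^2$. If $M$ is
orientable, its normal bundle has Euler number zero and is isomorphic to
$TM$. Hence $M$ is a torus. If $M$ is nonorientable, then $\chi(M)$ is
divisible by four \cite{Audin}, and $M$ is not a Klein bottle
\cite{Shevchishin,Nemirovski}. Thus $\chi(M)=-4n$ with $n\geq1$.

Conversely, the torus is realized by the Clifford torus. Proposition
\ref{prop:gluing} realizes all the remaining surfaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
On a sphere, the harmonic form $d\beta$ vanishes. The immersion would
then be minimal, which is impossible for a closed surface in $\C^2$. The
Clifford torus settles the case $g=1$, and Proposition \ref{prop:genus}
settles the case $g\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Translate and dilate the surface of Proposition \ref{prop:boundary} so
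that $B$ becomes the unit ball.
\end{proof}

\end{document}
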